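\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Singularity of discrete random matrices\\ with a prescribed zero pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n\times n$ matrices with independent integer entries, which are
required to be random only along a fixed $d$-regular bipartite graph, with
$d\ge n^{\varepsilon}$. If these entries have atoms at most $b$, we show that the
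matrix is singular with probability at most $(b+o(1))^d$, provided that the graph
has edge-connectivity of order $d$. When $d/\sqrt n\to\infty$ the graph may be
arbitrary. Both the rate and the scale $\sqrt n$ are optimal. For Bernoulli($p$)
entries with $p<1/2$ and a weakly expanding pattern, we prove that the singularity
probability is $(2+o(1))\,n(1-p)^d$, so that zero rows and columns account for
almost all of it.
\end{abstract}

\noindent{\small\bf AMS 2010 Classification:} {\small 60B20, 15B52, 05C50}

\noindent{\small\bf Keywords:} {\small Random matrices, sparse matrices, band
matrices, singularity probability, inversion of randomness, Finner's inequality.}

\section{Introduction and main results}

Let $\Gamma=(\xi_{ij})$ be an $n\times n$ matrix with independent entries, and let
$s_n(\Gamma)$ be its smallest singular value. Litvak and Rivasplata \cite{LR} showed
that $s_n(\Gamma)$ can be bounded from below even if some entries are identically
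zero. For square matrices they allowed a small proportion of zeros in each row, and
their bound on the probability of $s_n(\Gamma)=0$ decays like a power of $n$. They
also pointed out the evident obstruction to invertibility, a row or a column of
zeros. This raises two questions. How likely is singularity for a given pattern of
zeros, and when is the evident obstruction the only one that matters?

Without prescribed zeros the answers are now known. After the works
\cite{Kom,KKS,TV,BVW}, Tikhomirov \cite{T} proved that a matrix of i.i.d.\
Bernoulli($p$) entries, $p\le1/2$, is singular with probability $(1-p+o(1))^n$. The
asymptotic formula $(2+o(1))n(1-p)^n$ was obtained by Litvak and Tikhomirov
\cite{LT} for small $p$ (see also \cite{BR}), and by Jain, Sah and Sawhney
\cite{JSS} for every fixed $p<1/2$. Uniform distributions, including $p=1/2$, were
recently treated by Hu, Song and Wu \cite{HSW}.

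Less is known for patterns. Rudelson and Zeitouni \cite{RZ} and Cook \cite{C}
estimated $s_n(\Gamma)$ for broadly connected profiles. For discrete entries and
sublinear density, block band matrices were studied in \cite{JJLO}, and Han
\cite{Han} proved invertibility with high probability for a class of band matrices.
These results do not give the exponential rate of the singularity probability.

In this paper we find the rate, and for Bernoulli entries the exact asymptotics, for
general classes of patterns with as few as $n^\varepsilon$ random entries per line.

\smallskip

We view a set $G$ of positions as a bipartite graph whose $2n$ vertices are the rows
and the columns. For a set $U$ of vertices, $\partial U$ is the set of edges with
exactly one end in $U$. Throughout, $G$ is $d$-regular and $d\ge n^\varepsilon$. The
following conditions involve parameters $b,\gamma\in(0,1)$ and $h\ge1$.
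\begin{enumerate}
\item[(i)] Entries: \ the $\xi_{ij}$ are independent, integer valued, and
$|\xi_{ij}|\le n$.
\item[(ii)] Atoms: \ $\max_v\PP(\xi_{ij}=v)\le b$ for every $(i,j)\in G$.
\item[(iii)] Connectivity: \ $|\partial U|\ge\gamma d$ whenever $0<|U|<2n$.
\item[(iv)] Expansion: \ $|\partial U|\ge\gamma d\,\min\{|U|,\,2n-|U|,\,h\}$ for
every $U$.
\end{enumerate}
The entries need not be centered or identically distributed, and those outside $G$
may be deterministic. Condition (iii) holds for every connected vertex-transitive
graph. Condition (iv) will be used with a constant $h$, so it is much weaker than
the usual notions of expansion. It holds for graphs with a spectral gap of order
$d$, and also for periodic bands (see Section~\ref{bern}).

Our first theorem gives the exponential rate.

\begin{theorem}\label{rate}
Let $\varepsilon,\gamma,b,\delta\in(0,1)$. There are $C=C(b,\delta)$ and
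$n_0=n_0(\varepsilon,\gamma,b,\delta)$ with the following property. Suppose that
$n\ge n_0$, that (i) and (ii) hold, and that either (iii) holds or $d\ge C\sqrt n$.
Then
$$
\PP\bigl(s_n(\Gamma)=0\bigr)\le b^{(1-\delta)d}.
$$
\end{theorem}

\noindent{\bf Remarks. 1.} Put Bernoulli($p$) entries on $G$, with $p\le1/2$ fixed,
and zeros elsewhere. A given row vanishes with probability $(1-p)^d$. Hence the
singularity probability equals $(1-p+o(1))^d$ for \emph{every} regular pattern with
$d/\sqrt n\to\infty$, and for every pattern satisfying (iii). For random signs the
bound is $(1/2+o(1))^d$, which is attained by disjoint copies of $K_{d,d}$.

\noindent{\bf 2.} The scale $\sqrt n$ cannot be lowered, as a construction from
\cite{GKK} shows. Take $d$ copies of $K_{d,d}$ and delete an edge $(i_k,j_k)$ from
the $k$-th copy. Add a row $i_*$, a column $j_*$, and all edges $(i_*,j_k)$ and
$(i_k,j_*)$. This graph is connected and $d$-regular, and $n=d^2+1$. Each of its
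perfect matchings contains both new edges of some copy. So the Bernoulli($p$) matrix
is singular with probability at least $(1-p^2)^d$.

\medskip

The second theorem identifies the cause of singularity. Here $p$ may tend to zero.

\begin{theorem}\label{exact}
Let $\varepsilon,\gamma\in(0,1/2)$. There are $c=c(\varepsilon)>0$, and $h$, $n_0$
depending on $\varepsilon,\gamma$, with the following property. Suppose that
$n\ge n_0$, that $G$ satisfies (iv), and that
$n^\varepsilon/d\le p\le 1/2-\varepsilon$. Let $\Gamma$ have independent $0/1$
entries, those on $G$ being Bernoulli($p$). Then
$$
\PP\bigl(s_n(\Gamma)=0\text{ and $\Gamma$ has no zero row or column}\bigr)
\le e^{-cpd}(1-p)^d .
$$
In particular, if the entries outside $G$ vanish, then
$$
\PP\bigl(s_n(\Gamma)=0\bigr)=\bigl(2+O(e^{-cpd})\bigr)\,n(1-p)^d .
$$
\end{theorem}

The last formula fails at $p=1/2$, where equal rows matter. In the setting of
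\cite{LR} the pattern need not be regular, and we obtain the following.

\begin{coro}\label{dense}
For every $p\in(0,1/2)$ there is $\gamma_0>0$ with the following property. Let
$\Gamma$ have independent Bernoulli($p$) entries at prescribed positions and zeros
elsewhere. Let $d_1,\dots,d_{2n}$ be the numbers of these positions in the rows and
columns. If $d_k\ge(1-\gamma_0)n$ for all $k$, then
$$
\PP\bigl(s_n(\Gamma)=0\bigr)=(1+o(1))\sum_{k=1}^{2n}(1-p)^{d_k}.
$$
\end{coro}

These results concern exact singularity of integer matrices. We do not obtain
comparable estimates for $\PP(s_n(\Gamma)\le t)$ with $t>0$.

\smallskip

Approximation by nets costs a factor exponential in $n$, which is too much when the
target probability is exponential only in $d$. We count null vectors modulo an
integer instead, as was done with a prime modulus in \cite{Hu,FJLS,CMMM}. Our modulus
is a product of many primes of polynomial size. They are introduced one at a time,
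until some row sees a vector that is not equidistributed. This stopping rule and
Proposition~\ref{inv} are modular counterparts of Tikhomirov's threshold and
inversion of randomness \cite{T}. The proof of the proposition uses a sumset argument
going back to Hal\'asz \cite{Hal}. Rows are decoupled by Finner's inequality, in the
spirit of the bounds for homomorphisms of regular graphs in \cite{GT}. The possible
supports of a null vector are counted by combining cut counting with a covering
argument of the type used by Sapozhenko \cite{Sap}.

\section{Notation and preliminaries}

We write $e(y)=\exp(2\pi iy)$, and $\|y\|$ for the distance from $y\in\mathbb R$ to
$\Z$. The set of neighbors in $G$ of a vertex or a set of vertices is $N(\cdot)$. For
functions of a variable $x$ in a finite set, $\PP_x$, $\EE_x$ and $\|\cdot\|_r$ refer
to the uniform probability measure. Constants depend only on the fixed parameters,
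and $n$ (hence $d$) is always assumed large.

\subsection{Counting cuts.}

Let $\cN(m)$ be the number of vertex sets $U$ with $|\partial U|\le md$.

\begin{lemma}\label{cuts}
For all integers $m\ge1$ one has
\begin{equation}\label{cutcount}
\cN(m)\le N_0\,n^{\Lambda m}
\end{equation}
in each of the following cases: (a) condition (iii) holds, $N_0=1$ and
$\Lambda=\Lambda(\gamma)$; (b) $d\ge\sqrt n$, $N_0=21^{8n/d}$ and $\Lambda$ is an
absolute constant.
\end{lemma}

\begin{proof}
A graph with $v$ vertices and edge-connectivity $\lambda>0$ has at most $v^{2a}$ cuts
of size at most $a\lambda$, for every integer $a\ge1$ \cite{KS}. This gives (a).

For (b) we enumerate the top eigenspace, as in \cite{Kol}. In this proof
$|\cdot|$ is the Euclidean norm. Let $A$ be the adjacency matrix of $G$ divided by
$d$, and let $\Pi$ be the projection onto the span $E$ of its eigenvectors with
eigenvalues at least $1/2$. Since $\operatorname{tr}A^2=2n/d$, we have
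$\dim E\le8n/d$. If $f=\one_U$ and $\partial U$ has at most $md$ edges, then
$\ip f{(I-A)f}\le m$. So $|f-\Pi f|^2\le2m$ and $|f-Af|^2\le2m$. The rows of $A$ have
norm $d^{-1/2}$, so the vector $g=A\Pi f\in E$ satisfies
$$
|f-g|^2\le8m,\qquad \|g\|_\infty\le1+\sqrt{2m/d}.
$$
The $\ell_\infty$-ball of this radius in $E$ has a $1/5$-net, in $\ell_\infty$, of
cardinality at most $(21(1+m/d))^{\dim E}\le21^{8n/d}e^{8m}$. Rounding the net point
nearest to $g$ recovers $f$ except at $128m$ vertices or fewer. This proves (b).
\end{proof}

\subsection{Three more results.}

\begin{lemma}[Finner \cite{F}]\label{finner}
Let $x=(x_j)$ have independent coordinates, and let $F_i\ge0$ depend only on the
coordinates in a set $N_i$. If $r_i\ge1$ and $\sum_{i:\,j\in N_i}1/r_i\le1$ for every
$j$, then $\EE\prod_iF_i\le\prod_i(\EE F_i^{r_i})^{1/r_i}$.
\end{lemma}

\begin{lemma}[Odlyzko \cite{O}]\label{odl}
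Over any field, a vector with independent coordinates whose atoms are at most $b$
lies in a given subspace of codimension $k$ with probability at most $b^k$.
\end{lemma}

For a bipartite graph $H$, let $e_H^+(U)$ count the edges from rows in $U$ to columns
outside $U$, and put $e_H^-(U)=e^+_H(U^c)$. Let $\Delta(U)$ be the number of rows in
$U$ minus the number of columns in $U$. Note that $e_G^+(U)-e_G^-(U)=d\Delta(U)$.
The next lemma is a case of the circulation theorem.

\begin{lemma}[Hoffman \cite{Hof}]\label{hoff}
Let $H_0\subset H$ be bipartite graphs on one vertex set, with equally many rows and
columns, and let $d'$ be an integer. If
$e^+_H(U)-e^-_{H_0}(U)\ge d'\Delta(U)$ for every $U$, then there is a $d'$-regular
graph between $H_0$ and $H$.
\end{lemma}

\subsection{Reduction modulo primes.}

The conventions below apply to the proof of Theorem~\ref{rate}, in which we may
assume $\delta<1/10$. A law on a finite set with atoms at most $b$ is a mixture of
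laws whose atoms, with at most one exception, equal $0$ or $b$. After conditioning,
we may therefore assume that each entry $\xi$ on $G$ has two atoms of mass at least
$\beta=\min\{b,1-b\}$. If $u$ is the distance between them, then
\begin{equation}\label{char}
|\EE\, e(y\xi)|\le\exp(-8\beta^2\|yu\|^2),\qquad y\in\mathbb R.
\end{equation}

Put $\ell=d^K$, where the constant $K\ge5/\varepsilon$ is chosen in
Section~\ref{supp}. A \emph{modulus} is a product $q$ of distinct primes from
$[\ell,2\ell]$ with $1<q\le b^{-d}$. Its number of prime factors is $\omega=O(d)$.
Since $\ell>2n$, condition (ii) persists modulo each of these primes, and $u$ is
invertible in $\Z_q=\Z/q\Z$. A vector over $\Z_q$ is \emph{full} if all its
coordinates are invertible.

For a nonempty set $S$ of columns, let $\cE_S$ be the event that these columns form a
minimal linearly dependent set. If $\Gamma$ is singular, then some $\cE_S$ occurs.
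Let $J=\lfloor(1-4\delta)d\log(1/b)/\log(2\ell)\rfloor$.

\begin{lemma}\label{primes}
For each $S$ there are distinct primes $\ell_1,\dots,\ell_J\in[\ell,2\ell]$ whose
product $Q$ satisfies $b^{-(1-5\delta)d}\le Q\le b^{-(1-4\delta)d}$ and
$$
\PP(\cE_S)\le2\,\PP\bigl(\Gamma x=0\text{ for some full }x\in\Z_Q^S\bigr).
$$
\end{lemma}

\begin{proof}
On $\cE_S$, Cramer's rule gives an integer null vector with support $S$ and
coordinates bounded by $n^{2n}$. At most $n^2$ primes from $[\ell,2\ell]$ divide one
of its nonzero coordinates. As $\ell\ge n^5$ and $J=O(n)$, a random set of $J$ primes
from this interval avoids them with probability at least $1/2$. Now apply Fubini's
theorem. The bounds on $Q$ follow from $\ell^J\le Q\le(2\ell)^J$.
\end{proof}

\section{Concentration of random sums modulo $q$}

Let $\xi$ be a vector formed by $s$ entries of $\Gamma$ lying on $G$. For
$x\in\Z_q^s$ define
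$$
\LL_q(x)=\max_{v\in\Z_q}\PP(\ip\xi x=v),\qquad \rho_q(x)=q\LL_q(x),\qquad
F_q(x)=q^{s/d}\LL_q(x)\,\one_{\{x\text{ full}\}}.
$$
The vector $\xi$ will always be clear from the context. The quantity $\LL_q(x)$ does
not decrease if coordinates are deleted, or if $q$ is replaced by a divisor.

Given $S$, put $s_i=|N(i)\cap S|$, and let $x^i$ be the restriction of $x\in\Z_q^S$
to $N(i)\cap S$. The rows are independent and $\sum_is_i=d|S|$. So for every set
$X\subset\Z_q^S$ of full vectors,
\begin{equation}\label{first}
\EE\,|\{x\in X:\Gamma x=0\}|\le\sum_{x\in X}\ \prod_{i:\,s_i\ge1}\LL_q(x^i)
=\EE_x\,\one_X(x)\prod_{i:\,s_i\ge1}F_q(x^i).
\end{equation}

The key estimate is the following, with $\alpha=1/12$. Its proof is given in the last
section.

\begin{propo}\label{inv}
Fix $\sigma\in(0,1)$. Let $\sigma d\le s\le d$, and let $q\le b^{-(1-\delta)s}$ be a
modulus. Then for $1+1/n\le t\le4\ell$,
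$$
\PP_x\bigl(x\in\Z_q^s\text{ is full and }\rho_q(x)>t\bigr)\le(t\,d^{\alpha})^{-s}.
$$
\end{propo}

It yields moments of order slightly larger than $d$. This surplus in
Lemma~\ref{finner} will be used twice.

\begin{lemma}\label{long}
In the setting of Proposition~\ref{inv}, put $\nu=\alpha\sigma/(5K)$, $D=(1+\nu)d$
and $\widetilde F=F_q\one_{\{\rho_q\le4\ell\}}$. Then
$$
\EE_x\widetilde F^D\le(1+1/n)^Dq^{-(d-s)}+d^{-\alpha s/2}.
$$
In particular, $\|\widetilde F\|_D\le1+2/n$.
\end{lemma}

\begin{proof}
We have $F_q^D\le q^{-(d-s)}\rho_q^D$. The set $\{\rho_q\le1+1/n\}$ accounts for the
first term. The rest is covered by $O(\log d)$ sets $\{t<\rho_q\le2t\}$ with
$1+1/n\le t\le\min\{q,4\ell\}$. Each of them contributes at most
$$
q^{-(d-s)}(2t)^D(td^\alpha)^{-s}\le2^D(4\ell)^{\nu d}d^{-\alpha s}
\le2^Dd^{-3\alpha s/4}.\qedhere
$$
\end{proof}

Short sums need a different argument.

\begin{lemma}\label{short}
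(a) If $1\le s\le\delta d$ and $q\le b^{-(1-2\delta)d}$, then $\|F_q\|_d\le1$.

(b) There is $c_0=c_0(b)>0$ such that, if the modulus $q$ is prime, $1\le s\le d/4$
and $D=(1+\nu)d$ with $0\le\nu\le1/(2K)$, then
$\|F_q\|_D\le d^{s/d}(2s)^{-2c_0}$.
\end{lemma}

\begin{proof}
Take independent copies $\xi^0,\dots,\xi^m$ of $\xi$, where $m\ge s$, and let $B$ be
the matrix with rows $\xi^k-\xi^0$, $1\le k\le m$. Then
$\LL_q(x)^{m+1}\le\PP(Bx=0)$. Condition on $\xi^0$ and expose the columns in turn. By
Lemma~\ref{odl}, the kernel of $B$ modulo a given prime factor of $q$ has dimension
at least $r$ with probability at most $(sb^{m-s})^r$. If the largest of these
dimensions is $r$, then $B$ has at most $q^r$ full null vectors, and none if $r=0$.
Therefore
\begin{equation}\label{tall}
\sum_{x\text{ full}}\LL_q(x)^{m+1}\le\omega\sum_{r\ge1}(qsb^{m-s})^r .
\end{equation}
In case (a) take $m=d-1$. The right side is at most $1$, and the left side is
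$\EE_xF_q^d$.

In case (b) take $m+1=\lfloor d/2\rfloor$. The right side of \eqref{tall} is again at
most $1$. For full $x$, Fourier inversion, \eqref{char} and H\"older's inequality
give
$$
\LL_q(x)\le\frac1q\sum_{\theta\in\Z_q}\exp(-8\beta^2s\|\theta/q\|^2)\le\frac C{\sqrt s}.
$$
Also $\LL_q(x)\le b$, so $\LL_q(x)\le(2s)^{-8c_0}$ for a suitable $c_0$. Hence
$\EE_xF_q^D\le q^{\nu s}(2s)^{-4c_0d}$. It remains to use $q^\nu\le d$ and
$d\le D\le2d$.
\end{proof}

\section{Supports of null vectors}\label{supp}

Assume \eqref{cutcount}. Here we show that, in effect, few sets $S$ have to be
considered. We fix the constants
$$
M=\frac{2\Lambda+1}{\delta},\qquad
\kappa=\min\Bigl\{\frac{\alpha\varepsilon}{10M},\ \frac{c_0}{2+2M/\varepsilon}\Bigr\},
\qquad K=\frac{2M+5}{\kappa\varepsilon},
$$
so that $\ell^\kappa\ge n^{2M+5}$. Given $S$, call a row \emph{low} if
$1\le s_i\le\kappa d$, \emph{high} if $s_i\ge(1-\kappa)d$, and \emph{middle} if
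$\kappa d<s_i<(1-\kappa)d$. Let $l(S)$ be the number of low rows.

\begin{propo}\label{few}
One has $\PP(\cE_S)\le2e^2\,2^{-c_0l(S)}$ for every $S$, and
$$
\sum_S\PP(\cE_S)^\delta\le CN_0\,n^{2\Lambda}.
$$
\end{propo}

\begin{proof}
Let $\nu$ and $D$ be as in Lemma~\ref{long} with $\sigma=\kappa$. Put
$c_1=\alpha\kappa/10$ and $\kappa_2=\min\{\kappa/2,\,c_1\varepsilon/M\}$. Choose a
constant $\kappa_1>0$ so small that $R=2\kappa_1d/\nu$ satisfies
$(2\ell)^R\le d^{\alpha\kappa_2d}$.

Let $T$ be the set of middle rows, and let $Z$ be the set of columns in $S$ with at
least $\kappa_1d$ neighbors in $T$. Let $T_1$ consist of the middle rows with at
least $\kappa_2d$ neighbors in $S\setminus Z$, and put $T_0=T\setminus T_1$. Finally,
let $U(S)$ be the union of $S$ and the set of high rows, and let $w(S)$ count the
edges of $\partial U(S)$ that do not join $T_0$ to $Z$. Then
\begin{equation}\label{w}
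w(S)\le\sum_{i\text{ low}}s_i+\sum_{i\text{ high}}(d-s_i)+\kappa_2d|T_0|+d|T_1|.
\end{equation}

\noindent\underline{\em Step 1: The probability of $\cE_S$}.\quad
We work modulo the prime $q=\ell_1$ from Lemma~\ref{primes}. Then
$\rho_q\le2\ell$, so the truncation in Lemma~\ref{long} has no effect. Write
$F_i=F_q(x^i)$.

For a low row, $\log(2s_i)/s_i\ge\log(2\kappa d)/(\kappa d)$, and so
$(2s_i)^{-c_0}\le d^{-c_0s_i/(2\kappa d)}$. Lemma~\ref{short}(b) and the choice of
$\kappa$ give
$$
\|F_i\|_D\le2^{-c_0}n^{-Ms_i/d}.
$$
For a high row with $s_i<d$, each term in Lemma~\ref{long} is at most
$\frac12n^{-2M(d-s_i)}$. Thus every high row satisfies
$$
\|F_i\|_D\le(1+2/n)\,n^{-M(d-s_i)/d}.
$$
For $i\in T_0$ the same lemma gives $\EE_xF_i^D\le2d^{-\alpha\kappa d/2}$, whence
$$
\|F_i\|_D\le d^{-2c_1}\le d^{-c_1}n^{-M\kappa_2}.
$$
For $i\in T_1$, let $y$ be the restriction of $x^i$ to the columns outside $Z$. Then
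$F_i\le F_i':=\ell^{-\kappa}\rho_q(y)\one_{\{y\text{ full}\}}$.
Proposition~\ref{inv}, with $\sigma=\kappa_2$ and $t=2$, yields
$$
\|F_i'\|_R\le\ell^{-\kappa}\bigl(2^R+(2\ell)^Rd^{-\alpha\kappa_2d}\bigr)^{1/R}
\le3\ell^{-\kappa}\le d^{-c_1}n^{-M}.
$$
Each column occurs in at most $\kappa_1d$ of the functions $F_i'$, and
$d/D+\kappa_1d/R=(1+\nu)^{-1}+\nu/2\le1$. So Lemma~\ref{finner} applies to
\eqref{first} with these exponents. Using \eqref{w} and Lemma~\ref{primes}, we get
\begin{equation}\label{oneS}
\PP(\cE_S)\le2e^2\,2^{-c_0l(S)}\,n^{-Mw(S)/d}\,d^{-c_1|T|}.
\end{equation}
This contains the first assertion.

\smallskip
\noindent\underline{\em Step 2: The number of sets $S$}.\quad
We claim that at most $(\log n)^{Ct}$ pairs $(T_0,Z)$ arise from sets $S$ with
$|T|=t$. Counting edges gives $|Z|\le t/\kappa_1$. Each row of $T_0$ has at least
$\kappa d/2$ neighbors in $Z$, so both sets are empty if $Z$ is.

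Suppose that every vertex of a nonempty set $Y$ has at least $k$ neighbors in a set
$X$. A random choice gives $X^*\subset X$ with $|X^*|\le2|X|(\log n)/k$ and
$Y\subset N(X^*)$. Apply this to $(X,Y)=(T,Z)$ and to $(X,Y)=(Z,T_0)$. In both cases
$|X^*|=O(t(\log n)/d)$, so there are $e^{O(t)}$ choices for $X^*$. Then $Y$ is a
subset of cardinality $O(t)$ of the set $N(X^*)$, which has $O(t\log n)$ elements.
The claim follows.

If $S$ and $S'$ give the same pair $(T_0,Z)$, then all edges between $T_0$ and $Z$
lie in both $\partial U(S)$ and $\partial U(S')$. Hence
$$
|\partial(U(S)\triangle U(S'))|=|\partial U(S)\triangle\partial U(S')|\le w(S)+w(S').
$$
So at most $\cN(2m)$ sets $S$ with a given pair satisfy $w(S)<md$. By \eqref{oneS}
and \eqref{cutcount},
$$
\sum_S\PP(\cE_S)^\delta\le C\sum_{t\ge0}\bigl((\log n)^Cd^{-\delta c_1}\bigr)^t
\sum_{m\ge1}N_0\,n^{2\Lambda m-\delta M(m-1)}\le C'N_0\,n^{2\Lambda}.\qedhere
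$$
\end{proof}

\section{The exponential rate (proof of Theorem~\ref{rate})}

We first prove that, uniformly in $S$,
\begin{equation}\label{sharp}
\PP(\cE_S)\le Cb^{(1-5\delta)d}.
\end{equation}
Choose an integer $C_0\ge1$ with $2^{-c_0C_0}\le b$. If $l(S)\ge C_0d$, then
\eqref{sharp} follows from Proposition~\ref{few}. So let $l(S)<C_0d$.

Put $\sigma_0=\min\{\kappa,\delta\}$ and $\sigma_{k+1}=\delta\sigma_k/(2C_0)$. For
some $k<4C_0$, at most $d/4$ rows satisfy $\sigma_{k+1}d<s_i\le\sigma_kd$. Set
$\sigma=\sigma_k$, which takes one of finitely many fixed values. Call a row
\emph{heavy} if $s_i>\sigma d$, and \emph{light} if $1\le s_i\le\sigma d$.

Let $Y$ be the set of columns in $S$ with fewer than $d/4$ heavy neighbors. Each of
them has at least $d/2$ neighbors with $s_i\le\sigma_{k+1}d$. These neighbors are low
rows, so $|Y|\le2C_0\sigma_{k+1}d=\delta\sigma d$. For a heavy row $i$, let $y^i$ be
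the restriction of $x^i$ to the columns outside $Y$. It has
$s_i'\ge(1-\delta)s_i$ coordinates.

Take the primes from Lemma~\ref{primes}, and put $q_j=\ell_1\cdots\ell_j$, so that
$q_J=Q$. For a heavy row let $j(i)$ be the least $j$ with $q_j\ge Q^{s_i/d}$. Then
$$
q_{j(i)}\le2\ell\,b^{-(1-4\delta)s_i}\le b^{-(1-\delta)s_i'}.
$$
Thus Proposition~\ref{inv} applies to $x^i$ and $y^i$ modulo $q_j$ whenever
$j\le j(i)$. We say that the heavy row $i$ is \emph{irregular at level $j$} for $x$
if $j\le j(i)$ and $\rho_{q_j}(y^i)>1+1/n$. This depends only on $x$ modulo $q_j$.
If row $i$ is not irregular at level $j(i)$, then for every $j\ge j(i)$
\begin{equation}\label{done}
F_{q_j}(x^i)\le Q^{s_i/d}\LL_{q_{j(i)}}(y^i)\le1+1/n.
\end{equation}
We split the full null vectors modulo $Q$ into two classes.

\smallskip
\noindent\underline{\em Case 1: No row is irregular at any level}.\quad
Let $X\subset\Z_Q^S$ be the set of full vectors of this kind. In \eqref{first}, bound
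the heavy rows by \eqref{done}, and the light rows by Lemmas~\ref{finner} and
\ref{short}(a). The expected number of null vectors in $X$ is then at most $e$. This
set of null vectors is invariant under multiplication by the units of $\Z_Q$, of
which there are at least $Q/2$. So it is nonempty with probability at most $2e/Q$.

\smallskip
\noindent\underline{\em Case 2: Some row is irregular}.\quad
Fix the first level $j$ at which this happens and a row $i_0$ that is irregular at
this level. Reduce the null vector modulo $q=q_j$. It lies in the set $X$ of full
vectors in $\Z_q^S$ for which $i_0$ is irregular at level $j$ and no row is irregular
earlier. We estimate the factors in \eqref{first} on $X$.

Heavy rows with $j(i)<j$ satisfy \eqref{done}. A heavy row with $j(i)\ge j$ satisfies
$$
\rho_q(x^i)\le\ell_j\,\rho_{q_{j-1}}(y^i)\le4\ell,
$$
where $\rho_{q_0}=1$. So its factor equals the function $\widetilde F$ of
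Lemma~\ref{long}, and has $L_D$-norm at most $1+2/n$. Here $\nu$ and $D=(1+\nu)d$
correspond to the present $\sigma$. The factors of light rows have $L_d$-norm at most
$1$. We keep one more factor, the indicator that $y^{i_0}$ is full and
$\rho_q(y^{i_0})>1+1/n$. By Proposition~\ref{inv}, its mean is at most
$d^{-\alpha\sigma d/2}$.

This indicator depends only on columns outside $Y$. At such a column the reciprocals
of the exponents used so far sum to at most
$\frac34+\frac1{4(1+\nu)}\le1-\frac\nu8$. We may therefore give the indicator the
exponent $8/\nu$ in Lemma~\ref{finner}. It follows that $X$ contains a null vector
with probability at most $e^2d^{-\alpha\sigma\nu d/16}$. The sum over the $nJ$
choices of $(i_0,j)$ is $o(b^d)$.

\smallskip
The two cases and Lemma~\ref{primes} prove \eqref{sharp}. Combining it with
Proposition~\ref{few} gives
$$
\PP\bigl(s_n(\Gamma)=0\bigr)\le\max_S\PP(\cE_S)^{1-\delta}\sum_S\PP(\cE_S)^\delta
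\le N_0\,b^{(1-7\delta)d}.
$$
By Lemma~\ref{cuts}, we may take $N_0=1$ under (iii), and $N_0\le b^{-\delta d}$ if
$d\ge C(b,\delta)\sqrt n$. Replacing $\delta$ by $\delta/8$ finishes the proof. \qed

\section{Bernoulli matrices (proof of Theorem~\ref{exact})}\label{bern}

Put $\lambda=2p$. We generate the entries on $G$ in two stages. First keep each edge
independently with probability $\lambda$, obtaining a graph $H$. Then put independent
fair bits on $H$, and zeros on $G\setminus H$. The bits have more entropy than is
needed. Indeed, $\log(1-p)+p\log4$ is strictly concave and vanishes at $0$ and $1/2$.
So there are $\zeta\in(0,1/20)$ and $c>0$, depending only on $\varepsilon$, such that
\begin{equation}\label{gap}
2^{-(1-8\zeta)\lambda}\le e^{-cp}(1-p)\qquad\text{for }0<p\le1/2-\varepsilon.
\end{equation}
(A similar gap is exploited in \cite{JSS}.) We will remove the few atypical vertices
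of $H$ and apply Theorem~\ref{rate} to what is left.

\smallskip
\noindent\underline{\em Step 1: Typical graphs $H$}.\quad
Choose a large constant $r$, then a large integer $L\ge20r/\zeta$, and put
$h=L/\gamma$. With probability at least $1-e^{-3pd}$ the following hold.
\begin{enumerate}
\item[(a)] All degrees in $H$ are at most $20pd$.
\item[(b)] At most $r$ vertices are \emph{exceptional}, meaning that their degree
differs from $\lambda d$ by more than $\zeta\lambda d$.
\item[(c)] $|e^\pm_H(U)-\lambda e^\pm_G(U)|\le\zeta\lambda|\partial U|$ whenever
$|\partial U|\ge Ld$.
\end{enumerate}
Indeed, by Chernoff's bound (a) fails with probability at most $2ne^{-20pd}$. Degrees
on one side of $H$ are independent, so (b) fails with probability at most
$2(2ne^{-\zeta^2\lambda d/3})^{r/2}$. Property (c) fails with probability at most
$4\sum_{m\ge L}\cN(m+1)e^{-\zeta^2\lambda md/3}$. Now use Lemma~\ref{cuts}(a) and
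$pd\ge n^\varepsilon$. Note that $e^{-3pd}\le e^{-pd}(1-p)^d$.

\smallskip
\noindent\underline{\em Step 2: Short dependencies}.\quad
We claim that the event that $\Gamma$ has no zero row or column, but some set of at
most $r$ rows or at most $r$ columns is dependent, has probability at most
$Cn^re^{-2\varepsilon pd}(1-p)^d$.

By symmetry consider a minimal dependent set of columns. It contains two columns
$j\ne k$. By Cramer's rule, the coefficients of the dependency can be taken nonzero
and from a finite set depending only on $r$. Fix the columns and the coefficients. A
row adjacent to exactly one of $j,k$ satisfies the relation with probability at most
$1-p$. A row adjacent to both does so with probability at most
$$
b_2=p^2+(1-p)^2\le e^{-2\varepsilon p}(1-p).
$$
As $(1-p)^2\le b_2$, all rows satisfy it with probability at most $b_2^d$. The union
bound proves the claim.

\smallskip
\noindent\underline{\em Step 3: Removing the exceptional vertices}.\quad
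Fix $H$ satisfying (a)--(c), and reveal the exceptional rows. If they are
independent, choose equally many columns on which they form an invertible matrix.
Add the exceptional columns to these, obtaining a set $C_1$ with $|C_1|\le r$, and
reveal the columns in $C_1$. If they are independent, extend the exceptional rows to
a set $R_1$ such that the submatrix $\Gamma_1$ on $R_1\times C_1$ is invertible.
Reveal the rows in $R_1$. If the procedure fails, then either there is a zero row or
column, or the event of Step 2 occurs.

Otherwise, let $\Gamma'$ be the Schur complement of $\Gamma_1$ in $\Gamma$,
multiplied by $\det\Gamma_1$. It is singular exactly when $\Gamma$ is. Given what has
been revealed, its entries are independent integers bounded in terms of $r$. They
have atoms $1/2$ on the graph $H'$ obtained from $H$ by deleting $W=R_1\cup C_1$.

\smallskip
\noindent\underline{\em Step 4: A regular subgraph of $H'$}.\quad
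Let $V'$ be the vertex set of $H'$, and let $\emptyset\ne U\subsetneq V'$. Put
$\widetilde U=U$ if $|U|\le|V'|/2$, and $\widetilde U=U\cup W$ otherwise. Then
$\Delta(\widetilde U)=\Delta(U)$, and we claim that
\begin{equation}\label{approx}
|e^\pm_{H'}(U)-\lambda e^\pm_G(\widetilde U)|\le2\zeta\lambda|\partial\widetilde U|.
\end{equation}
If $|\partial\widetilde U|\ge Ld$, this follows from (c), because at most
$40rpd\le\zeta\lambda Ld$ edges of $H$ meet $W$. Otherwise, by (iv), the smaller of
$\widetilde U$ and its complement has at most $h$ vertices. This set lies in $V'$, so
its vertices are not exceptional. Only $O(1)$ edges join them to each other or to
$W$, and \eqref{approx} follows from (b).

By \eqref{approx}, $H'$ has edge-connectivity at least $\gamma\lambda d/2$. Keep each
edge of $H'$ with probability $\zeta$. By Chernoff's bound and the cut count of
\cite{KS}, some outcome $H_0$ has all its cuts within a factor $2$ of their
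expectations. Then $H_0$ has edge-connectivity at least $\zeta\gamma\lambda d/4$, and
$e^-_{H_0}(U)\le4\zeta\lambda|\partial\widetilde U|$. Put
$d'=\lfloor(1-6\zeta)\lambda d\rfloor$, so that $d'\ge6\zeta\lambda d$. By
\eqref{approx},
$$
e^+_{H'}(U)-e^-_{H_0}(U)\ge(1-6\zeta)\lambda\,e^+_G(\widetilde U)
-6\zeta\lambda\,e^-_G(\widetilde U)\ge d'\Delta(U).
$$
Lemma~\ref{hoff} gives a $d'$-regular graph between $H_0$ and $H'$. It satisfies
(iii) with $\zeta\gamma/4$ in place of $\gamma$, and $d'\ge pd\ge n^\varepsilon$. By
Theorem~\ref{rate} and \eqref{gap}, the conditional probability that $\Gamma'$ is
singular is at most
$$
2^{-(1-\zeta)d'}\le e^{-cpd}(1-p)^d.
$$
Together with Steps 1 and 2 this proves the first assertion, with a smaller $c$. Two
distinct lines share at most one entry. So if the entries outside $G$ vanish,
Bonferroni's inequalities show that a zero line occurs with probability
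$(2+O(n(1-p)^d))\,n(1-p)^d$. This gives the second assertion. \qed

\medskip

We now verify (iv) for the examples in the introduction. If $\lambda_2$ is the second
eigenvalue of $G$, then
$|\partial U|\ge\frac12(d-\lambda_2)\min\{|U|,2n-|U|\}$, which covers graphs with a
spectral gap.

Next let $G$ be the band $j-i\in\{1,\dots,d\}\pmod n$, and put $k=\lceil d/2\rceil$.
For each $t$, the rows $t-k+1,\dots,t$ and the columns $t+1,\dots,t+k$ span a copy of
$K_{k,k}$. If $u_t$ of its vertices lie in $U$, then it contains at least
$\frac k2\min\{u_t,2k-u_t\}$ edges of $\partial U$. If $|u_t-k|\le1$ for some $t$,
then $|\partial U|\ge k(k-1)/2$. Otherwise, since $|u_{t+1}-u_t|\le2$, we may pass to
the complement if necessary and assume that $u_t<k$ for all $t$. Each vertex lies in
$k$ copies and each edge in at most $k$, so $|\partial U|\ge k|U|/2$. Thus (iv) holds
with $\gamma=1/5$, for any fixed $h$ and large $d$.

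\medskip

\noindent{\bf Proof of Corollary~\ref{dense}.}\quad
Let $R$ be a set of rows and $C$ a set of columns with $|R|+|C|>n$, say
$|R|\ge|C|$. The number of prescribed positions in $R\times C$ is at least
$$
|C|(|R|-\gamma_0n)\ge(1-2\gamma_0)|R||C|\ge(1-2\gamma_0)\,n\,(|R|+|C|-n).
$$
By Lemma~\ref{hoff} with $H_0$ empty, the pattern contains a $d$-regular graph $G$
with $d=\lfloor(1-2\gamma_0)n\rfloor$. Its bipartite complement is $(n-d)$-regular,
so $\lambda_2\le n-d$, and (iv) holds with $\gamma=1/3$ for small $\gamma_0$. If
$\gamma_0$ is small in terms of $p$, the bound in Theorem~\ref{exact} is
$o((1-p)^n)$. By Bonferroni's inequalities, a zero line occurs with probability
$(1+o(1))\sum_k(1-p)^{d_k}$. \qed

\section{Proof of Proposition~\ref{inv}}

We need two lemmas. The first says that a random sum averages out a function that is
not too large.

\begin{lemma}\label{avg}
Let $f:\Z_q\to[0,A]$ have mean at most $a$. Let $\xi$ have $s$ coordinates, and let
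$1\le m\le s$. Then for every $z>0$,
$$
\PP_x\Bigl(\max_v\EE_\xi f(v-\ip\xi x)>z\Bigr)
\le q\Bigl(\frac{a+A\omega b^{s-m}}z\Bigr)^m .
$$
\end{lemma}

\begin{proof}
Take independent copies $\xi^1,\dots,\xi^m$ of $\xi$. Call $k$ \emph{free} if, modulo
every prime factor of $q$, the vector $\xi^k$ is outside the span of the earlier
copies. By Lemma~\ref{odl}, given those copies, $k$ fails to be free with probability
at most $\omega b^{s-m}$. Given all the copies, the values $\ip{\xi^k}x$ with $k$
free are independent and uniform on $\Z_q$. Bounding the other factors by $A$, we get
for each $v$
$$
\EE_x\bigl(\EE_\xi f(v-\ip\xi x)\bigr)^m
\le\EE\prod_{k=1}^m\bigl(a\one_{\{k\text{ free}\}}+A\one_{\{k\text{ not free}\}}\bigr)
\le(a+A\omega b^{s-m})^m.
$$
Apply Markov's inequality and the union bound.
\end{proof}

The second lemma controls the large Fourier coefficients. With $u_j$ the numbers from
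\eqref{char}, put
$$
\Theta(x)=\Bigl\{\theta\in\Z_q:\ \sum_j\|\theta u_jx_j/q\|^2\le\log^2d\Bigr\}.
$$

\begin{lemma}\label{res}
Fix $\sigma,C_1>0$. For $\sigma d\le s\le d$ and $2\le t\le d^{C_1}$,
$$
\PP_x\bigl(x\in\Z_q^s\text{ is full and }|\Theta(x)|\ge t\bigr)\le(t\,d^{1/11})^{-s}.
$$
\end{lemma}

\begin{proof}
The $u_j$ are invertible, so we may assume that they equal $1$. Let $\mu$ be the
uniform measure on $\Z_q$, and put
$$
k=\lfloor d^{1/10}\rfloor,\quad\eta=\frac1{100k},\quad\mu_0=\frac5{kt},\quad
r=\Bigl\lceil\frac{\log(kt)}\eta\Bigr\rceil,\quad
B(\theta)=\{a\in\Z_q:\|\theta a/q\|\le\eta\}.
$$
For a sequence $\theta_1,\dots,\theta_j$ write $B_i=\bigcap_{m\le i}B(\theta_m)$, with
$B_0=\Z_q$. Call the sequence \emph{terminal} if $j\le r$ and
$\mu(B_j)\le\mu_0<\mu(B_{j-1})$.

Let $x$ be full, and let $\Theta=\Theta(x)$ have at least $t$ elements. We first find
a terminal sequence in $\Theta$. For $\theta\in\Theta$, at most $\eta^{-2}\log^2d$
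coordinates of $x$ lie outside $B(\theta)$. Let $P$ be the set of all $a$ that belong
to $B(\theta)$ for all but an $\eta$-fraction of $\theta\in\Theta$. It is symmetric
and contains $0$. It also contains a coordinate of $x$, since
$\eta^{-3}\log^2d<s$. Hence $P$ generates $\Z_q$.

If $a$ belongs to the $k$-fold sumset $kP$, then $\|\theta a/q\|\le1/100$ for all but
$1\%$ of $\theta\in\Theta$. So
$|\sum_{\theta\in\Theta}e(\theta a/q)|\ge0.9|\Theta|$, and Parseval's identity gives
$\mu(kP)\le1/(0.81t)<1$. Consequently the Cayley graph of $P$ has a geodesic
$0=a_0,a_1,\dots,a_k$. The sets $a_{3i}+P$ with $3i<k$ are disjoint and lie in $kP$.
Therefore $\mu(P)\le4/(kt)$. For independent uniform
$\theta_1,\dots,\theta_r\in\Theta$ we now have
$$
\EE\,\mu(B_r)\le\mu(P)+(1-\eta)^r\le\mu_0 .
$$
Thus $\Theta$ contains a terminal sequence. For it, all but at most
$r\eta^{-2}\log^2d\le\sqrt d$ coordinates of $x$ lie in $B_j$.

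Next we count all terminal sequences. Call step $i$ \emph{large} if
$\mu(B_i)\le\sqrt\eta\,\mu(B_{i-1})$. Since $\mu_0\ge d^{-O(1)}$, there are $O(1)$
large steps, each with at most $q$ choices. Consider a step that is not large, and
let $\psi(\theta)$ be the average of $e(\theta a/q)$ over $a\in B_{i-1}$. The Fej\'er
kernel
$$
\sum_{|m|<10k}\Bigl(1-\frac{|m|}{10k}\Bigr)e(my)
=\frac1{10k}\Bigl|\sum_{0\le m<10k}e(my)\Bigr|^2
$$
is at least $5k$ when $\|y\|\le\eta$. Averaging it at $y=\theta_ia/q$ over
$a\in B_{i-1}$ gives $\sum_{|m|<10k}|\psi(m\theta_i)|\ge5k\sqrt\eta\ge2$. Hence
$|\psi(m\theta_i)|\ge1/(20k)$ for some $0<|m|<10k$. As
$\sum_\theta|\psi(\theta)|^2=1/\mu(B_{i-1})<1/\mu_0$ and $m$ is invertible in $\Z_q$,
there are only $d^{O(1)}$ choices for $\theta_i$. So the number of terminal sequences
is at most $r2^rq^{O(1)}d^{O(r)}=e^{O(d)}$.

By the union bound, the probability in the lemma is at most
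$$
e^{O(d)}\,2^s\mu_0^{\,s-\sqrt d}\le\Bigl(\frac C{kt}\Bigr)^s\le(td^{1/11})^{-s}.\qedhere
$$
\end{proof}

We turn to the proposition. Split the coordinates into blocks $I_1,I_2,I_3$ with
$|I_2|=|I_3|=r=\lfloor\delta s/4\rfloor$. Put $L=d^{C_1}$ with a large constant
$C_1$, and $\tau=\exp(-8\beta^2\log^2d)$. Note that $\tau$ is smaller than any fixed
negative power of $d$. We discard three events, each of probability at most
$\ell^{-2s}$.

First apply Lemma~\ref{avg} to the block $I_1$, with $f=q\one_{\{0\}}$ and $m=r$.
Since $q\omega b^{s-3r}\le\omega b^{\delta s/4}\le1$, we have
$\rho_q(x_{I_1})\le L$ outside an event of probability at most
$q(2/L)^r\le\ell^{-2s}$. Second, by Lemma~\ref{res}, the event that $x_{I_2}$ is full
and $|\Theta(x_{I_2})|>L$ has probability at most $L^{-r}\le\ell^{-2s}$.

Fix $x_{I_1}$ and a full $x_{I_2}$ outside these events. Let $g$ be the density, with
respect to the uniform measure, of $\sum_{j\in I_1\cup I_2}\xi_jx_j$. Then
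$0\le g\le L$. Write $g=g'+g''$, where $g'$ is the part of the Fourier series of $g$
with frequencies in $\Theta(x_{I_2})$. Each coefficient has modulus at most $1$, so
$|g'|\le L$ and $|g''|\le2L$. At the remaining frequencies the block $I_2$
contributes a factor of modulus at most $\tau$, by \eqref{char}. Parseval's identity
for the density of the block $I_1$ then gives
$$
\|g''\|_1\le\|g''\|_2\le\tau\sqrt L .
$$
Apply Lemma~\ref{avg} to the block $I_3$, with $f=|g''|$ and
$m=\lfloor r/2\rfloor$. Outside a third event, of probability at most
$q\bigl(2n(\tau\sqrt L+2L\omega b^{r/2})\bigr)^m\le\ell^{-2s}$, we obtain
$$
\max_v\EE\,\bigl|g''(v-\ip{\xi_{I_3}}{x_{I_3}})\bigr|\le\frac1{2n}.
$$
On the other hand, \eqref{char} gives for every $v$
$$
\bigl|\EE\, g'(v-\ip{\xi_{I_3}}{x_{I_3}})\bigr|
\le\sum_{\theta\in\Theta(x_{I_2})}\ \prod_{j=1}^s|\EE\, e(\theta x_j\xi_j/q)|
\le|\Theta(x)|+L\tau .
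$$
The density of $\ip\xi x$ at $v$ is $\EE\, g(v-\ip{\xi_{I_3}}{x_{I_3}})$. Hence every
full $x$ outside the three events satisfies
$$
\rho_q(x)\le|\Theta(x)|+1/n .
$$
If $\rho_q(x)>t\ge1+1/n$, this forces $|\Theta(x)|\ge\max\{2,t/2\}$. Since
$t\le4\ell$ and $\ell\ge d^5$, Lemma~\ref{res} bounds the probability in the
proposition by
$$
3\ell^{-2s}+(td^{1/11}/2)^{-s}\le(td^{1/12})^{-s}.
$$
The proof is finished. \qed

\end{document}
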